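\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\kk}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Pd}{\mathcal P}
\newcommand{\Qu}{\mathcal Q}
\newcommand{\Ss}{\mathcal S}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\Vg}{V^{\mathrm{gen}}}
\newcommand{\Vt}{V^{\mathrm{tor}}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tor}{\operatorname{Tor}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

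\begin{document}

\title[On pointed Hopf domains]{On pointed Hopf domains with finite Gelfand-Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every pointed Hopf domain with finite Gelfand-Kirillov dimension is a quantum group of finite Cartan type over a canonical Hopf subalgebra. We deduce the classification of all pointed Hopf algebras with finite Gelfand-Kirillov dimension whose associated graded algebra is a domain. We also prove that affine pointed Hopf domains with finite Gelfand-Kirillov dimension are Noetherian.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $\kk$ is algebraically closed of characteristic 0. Let $H$ be a pointed Hopf algebra with group of group-likes $G=G(H)$. The coradical filtration gives $\gr H\simeq R\#\kk G$, where $R$ is the diagram of $H$. The Yetter-Drinfeld module $V=R^1=\oplus_{g\in G}V_g$ is the infinitesimal braiding. We call \emph{labels} of $H$, or of $V$, the eigenvalues of $g$ on $V_g$, $g\in G$. For a diagonal braiding with matrix $(q_{ij})$ these are the $q_{ii}$.

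Suppose that $G$ is finitely generated abelian, that $V$ is of diagonal type and that no label is a root of 1. Andruskiewitsch and Angiono \cite[Th. 1.1]{AA}, extending \cite{AS}, proved that then the domains $H$ with finite Gelfand-Kirillov dimension are exactly the quantum groups $U(\D)$. Our first result has none of these hypotheses. The group algebra gets replaced by a Hopf algebra $K$; generic data over $K$ and the Hopf algebras $U(\D,K)$ are defined in the Appendix.

\begin{theorem}\label{th:A}
For any pointed Hopf algebra $H$, the following are equivalent:

(a). $H$ is a domain and $\GK H<\infty$.

(b). $H\simeq U(\D,K)$, where $K$ is a pointed Hopf domain with $\GK K<\infty$ whose labels are roots of 1, and $\D$ is a generic datum over $K$.

In this case $K$ is the largest Hopf subalgebra of $H$ whose labels are roots of 1, and $\GK H=\GK K+|\Delta^+_\D|$, where $\Delta^+_\D$ is the set of positive roots of $\D$.
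\end{theorem}

We next determine $K$ when its only label is 1. The answer is in terms of Poisson data $\Pd=(\bS,\bT,\beta)$, where $\bS$ is a connected solvable Poisson algebraic group, and their quantizations $\Qu(\Pd)$; see \S\ref{ss:data}. This gives the main classification theorem.

\begin{theorem}\label{th:B}
For any pointed Hopf algebra $H$, the following are equivalent:

(a). $\gr H$ is a domain and $\GK H<\infty$.

(b). $H$ is a domain, $\GK H<\infty$, and no label has finite order $>1$.

(c). $H\simeq U(\D,\Qu(\Pd,G))$, where $\Pd$ is a Poisson datum, $G$ is a torsion-free group with $\GK\kk G<\infty$ acting compatibly on $\Qu(\Pd)$, and $\D$ is a generic datum over $\Qu(\Pd,G)$.

In this case $\GK H=\GK\kk G+\dim\bS_u+|\Delta^+_\D|$, where $\bS_u$ is the unipotent radical of $\bS$.
\end{theorem}

When no label is a root of 1, we can also allow zero divisors.

\begin{theorem}\label{th:C}
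Let $H$ be a pointed Hopf algebra such that no label is a root of 1. Then $\GK H<\infty$ if and only if $\GK\kk G<\infty$ and $H\simeq U(\D,\kk G)$ for a generic datum $\D$. Such an $H$ is a domain if and only if $G$ is torsion-free.
\end{theorem}

We do not classify the Hopf algebras $K$ in Theorem \ref{th:A} that have labels of finite order $>1$. They include the De Concini-Kac quantum groups and examples from \cite{GZ}. We show that their braidings are again of finite Cartan type, in the sense of Proposition \ref{prop:domain}, and we prove the following result, which applies to all pointed Hopf domains.

\begin{theorem}\label{th:D}
Let $H$ be a pointed Hopf algebra with $\GK H<\infty$, such that $G$ is torsion-free or abelian. Then $\GK H$ is an integer. If $H$ is affine, then it is Noetherian.
\end{theorem}

Let us compare with earlier work. Two extreme cases of Theorem \ref{th:B} were known: the one in \cite{AS,AA}, and the case $G=1$, due to Etingof and Gelaki \cite[Th. 4.2]{EG}. Between them lie the Jordan plane and those Laistrygonian Nichols algebras of \cite{AAH1} that are domains; the liftings of the former were found in \cite{AAH2}. Nichols algebras over torsion-free nilpotent groups were studied in \cite{A}. Whether affine Hopf algebras with finite $\GK$ are Noetherian was asked in \cite{BG}. This is proved in \cite{AHV} when $R$ is affine and $V$ is of diagonal type, with some Dynkin diagrams excluded. One of the exclusions is an isolated vertex with label 1, and by \S\ref{ss:domain} such a vertex occurs in every domain having a label of finite order.

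We borrow several ideas. Lemma \ref{lem:growth} is a form of Rosso's growth argument \cite[L. 19]{R}, see also \cite{AAH1}; its use for conjugacy classes comes from \cite{A}. The evaluation at $\hbar=1$ of the quantization of \cite{EK} is the method of \cite{EG}, which we carry out with the nerves of Pulmann and \v Severa \cite{PS}. Theorem \ref{th:D} rests on \cite{AG} and \cite{H2}.

The paper is organized as follows. Section \ref{sec:growth} deals with the infinitesimal braiding. Theorems \ref{th:A} and \ref{th:C} are proved in Section \ref{sec:split}, Theorem \ref{th:B} in Section \ref{sec:one}, and Theorem \ref{th:D} in Section \ref{sec:noeth}.

\section{Growth of Nichols algebras over groups}\label{sec:growth}

\subsection{Filtrations}\label{ss:filt}

We refer to \cite{HS,M1} for Hopf and Nichols algebras, and to \cite{KL} for $\GK$ and the theorems of Gromov and Bass. The antipode is denoted $\Ss$ and the Nichols algebra of $W$ is $\B(W)$. A pre-Nichols algebra of $W$ is a graded braided Hopf quotient of $T(W)$ that maps onto $\B(W)$. Let $P_g(H)=\{x:\Delta(x)=x\ot1+g\ot x\}$, so that $V_g\simeq P_g(H)/\kk(1-g)$. If $x\in P_g(H)$ and $a\in H$, then $\Ss^2(x)=g^{-1}xg$ and
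\begin{equation}\label{eq:ad}
\Delta((\ad a)x)=(\ad a)x\ot1+a_{(1)}g\Ss(a_{(3)})\ot(\ad a_{(2)})x .
\end{equation}
The iterated comultiplication embeds $R^n$ in $V^{\ot n}$.

Let $\Lambda$ be the subgroup generated by $\supp V=\{g:V_g\ne0\}$. By \cite{M2}, the link-indecomposable component $H^\circ$ of $H$ that contains 1 is a Hopf subalgebra, stable under conjugation by $G$, with $\gr H^\circ=R\#\kk\Lambda$. Moreover $H=\oplus_tH^\circ t$, where $t$ runs over representatives of $G/\Lambda$.

Passing to an associated graded algebra, for an ascending or a descending filtration, does not increase $\GK$. We need two instances. First, let $A$ be a connected graded Hopf algebra in Yetter-Drinfeld modules over $G$, and $Q(A)=A^+/(A^+)^2$. Then $\oplus_n(A^+)^n/(A^+)^{n+1}$ is a pre-Nichols algebra of $Q(A)$, so that
\begin{equation}\label{eq:Q}
\GK\B(Q(A))\#\kk G\le\GK A\#\kk G .
\end{equation}
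Second, let $W$ be a finite-dimensional Yetter-Drinfeld module over an abelian group, and $W^{ss}$ its semisimplification, which is of diagonal type. A composition series of $W$ induces a filtration on any pre-Nichols algebra of $W$, whose associated graded is a pre-Nichols algebra of $W^{ss}$, cf. \cite{AAH1}. Hence $\GK\B(W^{ss})\le\GK\B(W)$. The degree and character of each composition factor are those of an eigenvector in $W$.

The next lemma is a variant of \cite[Th. 5.4]{Z}.

\begin{lemma}\label{lem:GK}
Let $(F_n)_{n\ge0}$ be an exhaustive Hopf filtration of $H$ with $F_0=\kk G$ and $\gr_FH=A\#\kk G$. If $A$ is affine and $\dim A^{\le n}\asymp n^d$, then $\GK H=d+\GK\kk G$.
\end{lemma}

\begin{proof}
Clearly $\GK H\ge\GK\gr_FH\ge d+\GK\kk G$. Let $C\subset F_s$ be a finite-dimensional subcoalgebra containing 1, and $X=G\cap C$. The subcoalgebra $C^n$ has coradical $\kk X^n$. Applying the right coaction of the degree zero part, we get $\gr_FC^n\subset A^{\le sn}\ot\kk X^n$. This gives the other inequality.
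\end{proof}

\begin{lemma}\label{lem:retr}
Consider finitely many commuting, locally finite coalgebra automorphisms of $H^\circ$ that fix $\Lambda$ pointwise. Let $H^\circ=\oplus_\mu H_\mu$ be the decomposition into joint generalized eigenspaces. There is a coalgebra retraction $\pi:H^\circ\to\kk\Lambda$ that vanishes on $H_\mu$ for all $\mu\ne1$.
\end{lemma}

\begin{proof}
The sum of the $H_\mu$, $\mu\ne1$, is a coideal. The quotient is pointed with coradical $\kk\Lambda$, and retracts onto it by \cite[5.4.2]{M1}.
\end{proof}

The left and right coactions defined by $\pi$ refine the decomposition to $H^\circ=\oplus H^{a,b}_\mu$, $a,b\in\Lambda$. This is compatible with the coradical filtration, and
\begin{equation}\label{eq:bigr}
\Delta(H^{a,b}_\mu)\subset\sum_{e,\nu}H^{a,e}_\nu\ot H^{e,b}_{\mu/\nu},\qquad \gr H^{a,b}_\mu\subset R_{ab^{-1}}\#b .
\end{equation}

\subsection{A growth criterion}

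In this subsection and the next one, $V$ is any Yetter-Drinfeld module over a group $G$, and $E=\B(V)\#\kk G$.

\begin{lemma}\label{lem:growth}
Let $y_1,y_2,\ldots\in\B(V)$ and let $A_n$ be the subalgebra generated by $y_1,\dots,y_n$. Assume that there are $\gamma_n\in G$ and a finite-dimensional subspace $1\in F\subset E$ such that, for all $n$,
$$y_n\notin A_{n-1},\qquad\Delta(y_n)\in\gamma_n\ot y_n+E\ot A_{n-1},\qquad y_n\in F^n.$$
Then $\GK E=\infty$.
\end{lemma}

\begin{proof}
We have $\Delta(A_n)\subset E\ot A_n$. Let $J=\{u\in A_{n-1}:uy_n\in A_{n-1}\}$. If $u\in J$, then $u_{(1)}\gamma_n\ot u_{(2)}y_n\in E\ot A_{n-1}$, so $J$ is a left coideal. If $J\ne0$, then it contains a group-like, necessarily 1, contrary to $y_n\notin A_{n-1}$. Thus $J=0$. By induction the $2^n$ products $y_{i_1}\cdots y_{i_s}$, $i_1<\dots<i_s\le n$, are linearly independent. They belong to $F^{n^2}$.
\end{proof}

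\begin{lemma}\label{lem:basic}
Assume that $\GK E<\infty$.
\begin{enumerate}
\item[(a)] Finitely generated subgroups of $G$ act locally finitely on $V$.
\item[(b)] Let $g,h\in\supp V$ and $\Gamma=\langle g,h\rangle$. For some $m\ge1$, $\gamma\mapsto\gamma^m$ is a homomorphism from $\Gamma$ to its center. Hence $gh=hg$ if $G$ is torsion-free.
\item[(c)] Let $gh=hg$ and $0\neq x\in V_g$ with $g\cdot x=qx$, $h\cdot x=px$, where $q$ is 1 or is not a root of 1. Let $W\subset V_h$ be finite-dimensional and stable under $g$ and $h$, with $x\notin W$. Then $\prod_{r=0}^{n-1}(1-pq^rg)=0$ on $W$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a). Otherwise there are a homogeneous $v\in V$ and elements $\gamma_n$ of length $\le n$ in finitely many generators, such that the $y_n=\gamma_nv\gamma_n^{-1}$ are linearly independent. This contradicts Lemma \ref{lem:growth}.

(b). By (a), $g$ and $h$ have finitely many conjugates in $\Gamma$. So the center of $\Gamma$ has finite index $m$, and the transfer to the center is $\gamma\mapsto\gamma^m$.

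(c). We work in $\B(\kk x\oplus W)$, which is $\N_0^2$-graded. Let $Y_n=(\ad x)^nW$. By \eqref{eq:ad},
$$\Delta(y)\in y\ot1+g^nh\ot y+E\ot(Y_0+\dots+Y_{n-1}),\qquad y\in Y_n.$$
If no $Y_n$ vanishes, list bases of $Y_0,Y_1,\dots$ in this order. All these elements have degree one in $W$, so none is in the subalgebra generated by the previous ones. This contradicts Lemma \ref{lem:growth}; thus some $Y_n=0$. By induction on $n$, the component of $\Delta((\ad x)^nw)$ in $\kk x^nh\ot W$ is $x^nh\ot\prod_{r<n}(1-pq^rg)w$. Since $x^n\ne0$, (c) follows.
\end{proof}

We record a special case of (c). Let $x\in V_g$, $y\in V_h$ be eigenvectors of an abelian group containing $g$ and $h$, with characters $\chi$, $\eta$. Then
\begin{equation}\label{eq:one}
\chi(g)=1\implies\chi(h)\eta(g)=1 .
\end{equation}
This holds trivially when $x$ and $y$ are proportional.

\subsection{Generic labels}

Assume that $\GK E<\infty$. By Lemma \ref{lem:basic} (a), $V_g$ is the sum of the generalized eigenspaces $V_g^{(q)}$ of $g$. Let $\Vt$ be the sum of the $V_g^{(q)}$ with $q$ a root of 1, and $\Vg$ the sum of the others. These are Yetter-Drinfeld submodules and $V=\Vg\oplus\Vt$.

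\begin{prop}\label{prop:gen}
If $q$ is not a root of 1 and $V_g^{(q)}\ne0$, then $\dim V_g^{(q)}=1$ and $g$ commutes with $\supp V$. Moreover $\Vg$ is finite-dimensional, of finite Cartan type.
\end{prop}

\begin{proof}
Let $h\in\supp V$ and let $\Gamma$, $m$ be as in Lemma \ref{lem:basic} (b). Let $W$ be the $\Gamma$-module generated by a nonzero finite-dimensional subspace of $V_g^{(q)}$. We argue as with the full twist, cf. \cite{F}. The only eigenvalue of $\Ss^{-2}$ on $W$ is $q$, and the only eigenvalue of the central element $g^m$ is $q^m$. If $\gamma\in\supp T^n(W)$, then $\gamma^m=g^{mn}$. Hence $\Ss^{-2m}$ and $g^{mn}$ act in the same way on the primitive elements in $T^n(W)$. If these are not zero, then $q^{mn}=q^{mn^2}$, that is $n=1$. Thus $\B(W)=T(W)$, which forces $\dim W=1$. The first claim follows.

In particular $\Vg$ is of diagonal type. By \cite[L. 1.2]{AA}, the sum of any $\theta$ of the lines $V_g^{(q)}$ is of finite Cartan type, and its Nichols algebra has $\GK\ge\theta$. So $\theta$ is bounded.
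\end{proof}

Let $\kk x_1,\dots,\kk x_\theta$ be these lines, with $x_i\in V_{g_i}$. They are permuted by $G$. The $g_i$ are central in $\Lambda$, and $\Lambda$ acts on $x_i$ by a character $\chi_i$. We set $q_{ij}=\chi_j(g_i)$. Then $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type.

\subsection{The braiding of a domain}\label{ss:domain}

\begin{prop}\label{prop:domain}
Let $H$ be a pointed Hopf domain with $\GK H<\infty$.
\begin{enumerate}
\item[(a)] $\Lambda$ is abelian, and $c^2=\id$ on $\Vg\ot\Vt$.
\item[(b)] Let $W\subset V$ be a finite-dimensional Yetter-Drinfeld module over a subgroup of $\Lambda$. In the Dynkin diagram of $W^{ss}$ the vertices with label 1 are isolated, and the others form a diagram of finite Cartan type.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\kk G$ is a domain, $G$ is torsion-free and $\Lambda$ is abelian. Let $x,y$ be eigenvectors as in \eqref{eq:one}. We claim that
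\begin{equation}\label{eq:N}
\chi(g)\text{ has order }N<\infty\implies(\chi(h)\eta(g))^N=1 .
\end{equation}
We may assume $N>1$. We use powers of skew-primitive elements, as in \cite{GZ,WZZ}. Since $\chi\ne\varepsilon$, $x$ lifts to an eigenvector $a\in P_g(H)$. By the quantum binomial formula, $a^N\in P_{g^N}(H)$. If $a^N=\nu^N(1-g^N)$ with $\nu\in\kk$, the same formula gives $(a+\nu g)^N=\nu^N$. As $H$ is a domain, $a+\nu g\in\kk$, which is absurd. So $a^N$ has nonzero class in $V_{g^N}$, with character $\chi^N$ and label 1. Now \eqref{eq:N} follows from \eqref{eq:one}.

On $x_i\ot\Vt_h$, $c^2$ is given by the operator $\chi_i(h)g_i$. By Lemma \ref{lem:basic} (c), this is diagonalizable and its eigenvalues are powers of $q_{ii}$. They are roots of 1 by \eqref{eq:N}, hence equal to 1. This proves (a).

By \eqref{eq:N} and (a), the vertices with label 1 are isolated and the rest is of Cartan type. The root system is finite by \cite{AG}, so the Cartan matrix is of finite type by \cite{H1}.
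\end{proof}

\section{The generic part of a pointed Hopf algebra}\label{sec:split}

The goal of this section is the following result; we assume its hypotheses throughout.

\begin{theorem}\label{th:split}
Let $H$ be a pointed Hopf algebra with $\GK H<\infty$, such that $c^2=\id$ on $\Vg\ot\Vt$. Then $H$ has a largest Hopf subalgebra $K$ whose labels are roots of 1, and $H\simeq U(\D,K)$ for a generic datum $\D$.
\end{theorem}

\subsection{The diagram}

On a Yetter-Drinfeld module over $\Lambda$, let $\kappa_i$ be the operator that acts as $\chi_i(h)g_i$ in degree $h$. It is a natural automorphism, compatible with tensor products. We say that a vector has \emph{weight} $\alpha=\sum_jb_j\alpha_j\in\Z^\theta$ if each $\kappa_i$ multiplies it by $q_{ii}^{\sum_ja_{ij}b_j}$. These scalars determine $\alpha$. The vector $x_j$ has weight $\alpha_j$, and $\Vt$ has weight 0 by hypothesis. As $R^n\subset V^{\ot n}$, we get a grading
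$$R=\oplus_{\alpha\in\N_0^\theta}R^{[\alpha]},\qquad R^{[0]}=\oplus_n\,R^n\cap(\Vt)^{\ot n}.$$
The height $\sum_jb_j$ counts the tensor factors in $\Vg$, so it is preserved by $G$. It defines a grading of the Hopf algebra $\gr H$, with degree zero part $L=R^{[0]}\#\kk G$.

\begin{lemma}\label{lem:diagram}
The algebra of right coinvariants of the projection $\gr H\to L$ is $\B(\Vg)$. Thus the multiplication $\B(\Vg)\ot L\to\gr H$ is bijective.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, Lemma \ref{lem:basic} applies to $Q(R)$. Suppose that $Q(R)_h$ contains a nonzero vector of $\N_0$-degree $\ge2$ and weight $\sum b_j\alpha_j\ne0$. Since $(a_{ij})$ is of finite type, $b=\sum_ja_{ij}b_j>0$ for some $i$. Let $W$ be the $\langle g_i,h\rangle$-module generated by this vector. Lemma \ref{lem:basic} (c) with $x=x_i$ gives $q_{ii}^{b+r}=1$ for some $r\ge0$, a contradiction. Hence $R$ is generated by $\Vg$ and $R^{[0]}$.

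For $r\in R^{[0]}$ let $[x_i,r]=x_ir-(g_i\cdot r)x_i$. Since $\kappa_i=\id$ on $R^{[0]}$, the comultiplication of $R$ satisfies
$$\Delta[x_i,r]=[x_i,r^{(1)}]\ot r^{(2)}+g_i\cdot r^{(1)}\ot[x_i,r^{(2)}].$$
By induction on $\deg r\ge1$, $[x_i,r]$ is primitive of degree $\ge2$, hence 0. Therefore $\gr H=\B(\Vg)L$. As $\B(\Vg)$ consists of coinvariants, the lemma follows.
\end{proof}

\subsection{The Hopf subalgebra $K$}

The automorphism $\Ss^2$ of $\gr H$ fixes $G$, acts on $V_g$ as $g^{-1}$, and is compatible with the embeddings $R^n\subset V^{\ot n}$. So it is locally finite on $\gr H$, and then on $H$. Let $K$ be the largest subcoalgebra contained in the sum of those generalized eigenspaces of $\Ss^2$ whose eigenvalue is a root of 1. This sum is a subalgebra stable under $\Ss$; hence $K$ is a Hopf subalgebra containing $G$. By the preceding description of $\Ss^2$, $K$ is the largest Hopf subalgebra whose labels are roots of 1. In particular $\gr K\subset L$.

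\begin{lemma}\label{lem:K}
$\gr K=L$.
\end{lemma}

\begin{proof}
Conjugation by $g_i$ is locally finite on $\gr H^\circ$, hence on $H^\circ$. Apply Lemma \ref{lem:retr} to $\Ss^2$ and the conjugations by $g_1,\dots,g_\theta$, and write $\mu=(\mu_0,\mu_1,\dots,\mu_\theta)$. Give $H^{a,b}_\mu$ the degree
\begin{equation}\label{eq:deg}
\big(\chi_i(ab^{-1})\mu_i\big)_{1\le i\le\theta}\in(\kk^\times)^\theta .
\end{equation}
By \eqref{eq:bigr} this is a coalgebra grading of $H^\circ$, and it induces on $R\#\kk\Lambda$ the grading by the eigenvalues of the $\kappa_i$ on $R$. So only degrees corresponding to weights in $\N_0^\theta$ occur. It follows that the component $C$ of trivial degree is a subcoalgebra, with $\gr C=R^{[0]}\#\kk\Lambda$. Now $C$ is a sum of spaces $H^{a,b}_\mu$, and the eigenvalues of $\Ss^2$ on $\gr C$ are roots of 1. Hence $C\subset K$, and $L\subset\gr K$.
\end{proof}

Comparing associated graded spaces, we see that $C=K\cap H^\circ$. This is a Hopf subalgebra containing $K^\circ$, and $K=CG$.

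\subsection{Lifting}

Let $e_i\in P_{g_i}(H)$ be the unique lifting of $x_i$ with $g_ie_ig_i^{-1}=q_{ii}e_i$, and let $M$ be the span of $e_1,\dots,e_\theta$. By uniqueness, $M\simeq\Vg$ as $G$-modules.

\begin{lemma}\label{lem:M}
$M$ is a Yetter-Drinfeld module over $K$, for the adjoint action and the coaction $e_i\mapsto g_i\ot e_i$. Each line $\kk e_i$ is stable under $C$.
\end{lemma}

\begin{proof}
Let $P=\{u\in H:\Delta(u)\in u\ot1+K\ot H\}$. We claim that $P=K\oplus M$. The leading term of $u\in P$ satisfies the same condition in $\gr H$, with $L$ instead of $K$; so do its components for the height grading. A component of positive height is then coinvariant, so it belongs to $\B(\Vg)$, and it is primitive there. Thus the leading term is in $L+\Vg$, and the claim follows by induction on the coradical degree.

If $k\in K$, then $(\ad k)e_i\in P$ by \eqref{eq:ad}. This element also belongs to $Ke_iK$, on which no eigenvalue of $\Ss^2$ is a root of 1. Hence it belongs to $M$. The Yetter-Drinfeld condition is \eqref{eq:ad}.

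Fix $j\ne i$, and for $k\in C$ let $f(k)$ be the coefficient of $e_j$ in $(\ad k)e_i$. Then
$$f(k_{(1)})g_jk_{(2)}=k_{(1)}g_if(k_{(2)}),\qquad f(g_jkg_j^{-1})=q_{jj}q_{ji}^{-1}f(k);$$
the first equality is the Yetter-Drinfeld condition. Suppose that $f\ne0$. Choose $k\in H^{a,b}_\mu\subset C$ of minimal coradical degree with $f(k)\ne0$. The first equality gives $g_jb=ag_i$, and the second gives $\mu_j=q_{jj}q_{ji}^{-1}$. So the $j$-th entry of \eqref{eq:deg} is $q_{jj}^{2-a_{ji}}\ne1$, contrary to $k\in C$.
\end{proof}

Thus $\chi_i$ extends to a character of $C$. These characters commute, because the braiding of $M$ is $C$-linear.

\begin{proof}[Proof of Theorem \ref{th:split}]
Let $i\ne j$, $n=1-a_{ij}$, $h=g_i^ng_j$ and $r_{ij}=(\ad e_i)^ne_j$. It is well known that $r_{ij}\in P_h(H)$, see \cite{AS}. The weight $n\alpha_i+\alpha_j$ does not occur in $V$. Hence $r_{ij}=\lambda_{ij}(1-h)$ with $\lambda_{ij}\in\kk$, where we take $\lambda_{ij}=0$ if $h=1$. Set also $\lambda_{ii}=0$.

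Suppose that $\lambda_{ij}\ne0$. Then $g_i$ and $g_j$ commute with $r_{ij}$, so that $q_{ii}^nq_{ij}=1=q_{ji}^nq_{jj}$. Since $q_{ij}q_{ji}=q_{ii}^{1-n}$, we get $q_{ji}=q_{ii}$ and $q_{ii}^nq_{jj}=1$. The labels in one connected component are positive powers of a single scalar, so $i\not\sim j$. Then $n=1$, $\lambda_{ji}=-q_{ji}\lambda_{ij}$, and $\chi_i(r_{ij})=\lambda_{ij}(1-q_{ii}^2)\ne0$. Applying $\chi_i$ to
$$(\ad k)r_{ij}=(\chi_i\chi_j)(k)\,r_{ij},\qquad k\in C,$$
we obtain $\chi_i\chi_j=\varepsilon$. So the form $\lambda(e_i\ot e_j)=\lambda_{ij}$ is $C$-invariant. It is also $G$-invariant, as one sees by conjugating the relations $r_{ij}=\lambda_{ij}(1-h)$.

Therefore $\D=(M,\lambda)$ is a generic datum over $K$, and there is a Hopf algebra map $U(\D,K)\to H$. Let $\widetilde B\subset T(M)$ be a graded subspace that projects isomorphically onto $\B(M)$. The multiplication $\widetilde B\ot K\to U(\D,K)$ is bijective by Theorem \ref{th:U}. The multiplication $\widetilde B\ot K\to H$ is bijective by Lemmas \ref{lem:diagram} and \ref{lem:K}. Hence $U(\D,K)\simeq H$.
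\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
(a) $\Rightarrow$ (b) follows from Proposition \ref{prop:domain} and Theorem \ref{th:split}. The converse and the formula for $\GK H$ are in Theorem \ref{th:U}. Suppose that $H=U(\D_1,K_1)$, where the labels of $K_1$ are roots of 1. Then $K_1\subset K$, and by Theorem \ref{th:U} (a) the module in $\D_1$ is the $M$ above. Since $H=\widetilde B\ot K_1=\widetilde B\ot K$, we get $K_1=K$.
\end{proof}

A domain with finite $\GK$ is an Ore domain \cite{KL}. A crossed product of an Ore domain by a torsion-free polycyclic-by-finite group is a domain, see \cite{KLM} and \cite[\S37]{P}. Together with Gromov's theorem, this gives:
\begin{itemize}
\item[$(*)$] If $A$ is a domain with finite $\GK$, $G$ is a torsion-free group acting on $A$, and $\GK\kk G<\infty$, then $A\#\kk G$ is a domain.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:C}]
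If $\GK H<\infty$, then $\Vt=0$ and Theorem \ref{th:split} applies, with $K=\kk G$. The rest follows from Theorem \ref{th:U} and $(*)$.
\end{proof}

\section{Hopf algebras whose only label is 1}\label{sec:one}

We first quantize a class of Poisson Hopf algebras without a formal parameter. Then we reduce the general case to this class by a twist.

\subsection{Admissible Hopf algebras}

\begin{definition}
Let $A$ be a pointed Hopf algebra with $G(A)$ finitely generated abelian and $\dim V<\infty$. We say that $A$ is an \emph{admissible Hopf algebra} if $G(A)$ acts unipotently on $V$. If instead $A$ is a commutative Poisson Hopf algebra, we say that it is an \emph{admissible Poisson Hopf algebra} if $\{g,h\}=0$ for all $g,h\in G(A)$ and the operators $\xi_g=g^{-1}\{g,-\}$ are nilpotent on $V$.
\end{definition}

In the Poisson case the $\xi_g$ commute with each other and preserve each $P_h(A)$, so they do act on $V$. To treat both cases together, let $m$ be the multiplication, and let $b$ be either $m-m^{op}$ or the Poisson bracket.

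\begin{lemma}\label{lem:filt}
An admissible $A$ has an exhaustive Hopf filtration, indexed by pairs $(n,d)$ with $0\le d\le sn$ in lexicographic order, that is strictly lowered by $b$. The associated graded Hopf algebra $\bar A=\bar R\ot\kk G(A)$ is commutative and coradically graded by $n$. The algebra $\bar R$ is a polynomial algebra, and is an associated graded algebra of the diagram of $A$.
\end{lemma}

\begin{proof}
In both cases $\Delta b=(b\ot m+m^{op}\ot b)\Delta_{A\ot A}$. Iterating,
\begin{equation}\label{eq:coder}
\Delta^{(n)}b=\sum\big(m^{op}\ot\cdots\ot m^{op}\ot b\ot m\ot\cdots\ot m\big)\Delta^{(n)}_{A\ot A}.
\end{equation}
Since $b$ vanishes on the coradical, it respects the coradical filtration and passes to $E=\gr A$.

Choose a flag $V_0\subset\dots\subset V_s=V$ of $G(A)$-graded subspaces that is strictly lowered by all $g-1$, respectively all $\xi_g$. It filters $E^1=V\ot\kk G(A)$, and we filter $E^n$ through the embedding $E^n\subset(E^1)^{\ot n}$. The comultiplication of $E$ is filtered by coassociativity. On $E^1\ot E^0+E^0\ot E^1$ the maps $m$, $m^{op}$ are filtered and $b$ is strictly lowering. The same then holds in all degrees, by \eqref{eq:coder} and because $m$ is a coalgebra map. Take as term $(n,d)$ the preimage in $A_n$ of the $d$-th term of $E^n$. The antipode is filtered, because the lowest term is a Hopf subalgebra.

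Now $\bar A$ is commutative, and $\bar A^n\to(\bar A^1)^{\ot n}$ is injective by construction. Finally $\bar R$ is a connected graded commutative Hopf algebra, hence a polynomial algebra by the theorem of Hopf and Leray.
\end{proof}

If $\GK A<\infty$, then $\bar R$ has finitely many variables. Then $\bar A$, $A$ and the diagram of $A$ are affine. By Lemma \ref{lem:GK}, the number of variables is $\GK A-\GK\kk G(A)$.

\subsection{Quantization}

We recall the results of \cite{PS}. Let $\mathsf{BrCom}$ be the braided monoidal category freely generated by a commutative algebra $\bullet$. Let $\mathsf{iCom}$ be the linear symmetric monoidal category with infinitesimal braiding $t$, freely generated by a commutative algebra $\bullet$ such that $m\circ t=0$. A lax monoidal functor $(N,J)$ from either category to vector spaces satisfies the \emph{nerve condition} if the maps $\kk\to N(\bullet^0)\to N(\bullet)$ and $N(\bullet^2)^{\ot(n-1)}\to N(\bullet^n)$ are bijective. The last map is given by $J$ and the multiplication of adjacent factors. Then:
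\begin{itemize}
\item Hopf algebras with bijective antipode are equivalent to braided lax monoidal functors on $\mathsf{BrCom}$ with the nerve condition;
\item Poisson Hopf algebras are equivalent to linear symmetric lax monoidal functors on $\mathsf{iCom}$ with $N(t)J=0$ and the nerve condition.
\end{itemize}
The nerve of $A$ has $N(\bullet^n)=A^{\ot(n-1)}$, and its maps are composed of the structure maps of $A$. Conversely $A=N(\bullet^2)$, with structure maps composed of the $N(\phi)$, $J$ and the inverses of the bijections above.

Fix a rational Drinfeld associator $\Phi$ \cite{D}.

\begin{prop}\label{prop:quant}
There is an equivalence $\Qu$ from admissible Poisson Hopf algebras to admissible Hopf algebras. The functor $\Qu$ and its inverse preserve the underlying vector spaces and linear maps, the group-likes and the graded space $V$. The filtration of Lemma \ref{lem:filt} is a Hopf filtration for both structures, with the same $\bar A$. A commutative Hopf algebra with zero bracket is unchanged.
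\end{prop}

\begin{proof}
\emph{Step 1.} Let $PB_n$ be the pure braid group, and $\mathfrak t_n$ the Drinfeld-Kohno Lie algebra with generators $t_{ij}$. In $\kk\mathsf{BrCom}$ and in $\mathsf{iCom}$, the space of morphisms $\bullet^n\to\bullet^l$ is a direct sum over the maps $f:\{1,\dots,n\}\to\{1,\dots,l\}$. After composing with a braid, $f$ is monotone, and the summands are
$$\kk\ot_{\kk PB_f}\kk PB_n,\qquad\text{respectively}\qquad\kk\ot_{U(\mathfrak t_f)}U(\mathfrak t_n).$$
Here $PB_f$ and $\mathfrak t_f$ are the products of the groups and Lie algebras attached to the fibres of $f$. Complete with respect to the augmentation ideals of $\kk PB_n$ and $U(\mathfrak t_n)$.

The completion of $\mathsf{iCom}$ is braided, with associator $\Phi(t_{12},t_{23})$ and with the symmetry composed with $e^{t/2}$ as braiding. In it $\bullet$ is still a commutative algebra, so it receives a braided strong monoidal functor $\Psi$ from $\mathsf{BrCom}$. For each parenthesization, $\Phi$ gives an isomorphism between the completions of $\kk PB_n$ and $U(\mathfrak t_n)$ \cite{D}. If each fibre of $f$ is a block of the parenthesization, this restricts to an isomorphism between the completions of $\kk PB_f$ and $U(\mathfrak t_f)$. Hence $\Psi$ is an equivalence of the completed categories.

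\emph{Step 2.} Call $N$ \emph{smooth} if each vector in each $N(\bullet^n)$ is killed by a power of the augmentation ideal. Smooth functors extend to the completions, so $\Psi$ identifies the smooth functors on the two categories. We compare the lax monoidal structures. If $J$ is symmetric lax monoidal and $N(t)J=0$, then $e^{t/2}$ and $\Phi$ act trivially on the relevant images of $J$; so $J$ is braided lax monoidal.

Conversely, let $J$ be braided lax monoidal. Then $N(e^t)J=J$, hence $N(t)J=0$. If $v$ is in the image of $J(J\ot\id)$, then $t_{12}v=0$, and $t_{23}\Phi v=0$ by associativity. The first equality gives $\Phi v=v+\varphi t_{23}v$ for a series $\varphi$. So $(1+t_{23}\varphi)t_{23}v=0$, whence $t_{23}v=0$ and $\Phi v=v$. Thus $J$ is symmetric lax monoidal.

\emph{Step 3.} Let $A$ be admissible, of either kind. By Lemma \ref{lem:filt} its nerve is filtered, and the associated graded is the nerve of the commutative Hopf algebra $\bar A$ with zero bracket. So the augmentation ideals strictly lower the filtration. Each index has finitely many predecessors, hence the nerve is smooth.

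The functor that corresponds to it by Step 2 has the same spaces. Its maps are filtered and have the same associated graded, since $\Phi$ and $e^{t/2}$ have constant term 1. So it satisfies the nerve condition. It defines on the vector space $A$ a structure $A'$ of the other kind, which is filtered with associated graded $\bar A$. As $\bar A$ is coradically graded, $A'$ has the same coradical filtration, group-likes and graded space $V$ as $A$. The commutator or bracket of $A'$ strictly lowers the filtration, so $A'$ is admissible. The equivalence in Step 2 therefore restricts to the admissible objects. The last claim holds because the augmentation ideals act by zero in that case.
\end{proof}

\subsection{Poisson data}\label{ss:data}

Let $\bS$ be a connected solvable affine algebraic group. The Hopf algebra $\kk[\bS]$ is pointed, and its group-likes form the character group $X(\bS)$. Its infinitesimal braiding is dual to the abelianization of $\bS_u$, graded by the weights of a maximal torus. So $\kk[\bS]$ is link-indecomposable exactly when the center of $\bS$ is unipotent.

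\begin{definition}
A \emph{Poisson datum} is a triple $\Pd=(\bS,\bT,\beta)$, where
\begin{itemize}
\item $\bS$ is a connected solvable Poisson algebraic group with unipotent center, such that $\kk[\bS]$ is admissible;
\item $\bT\subset\bS$ is a closed diagonalizable subgroup on which the Poisson tensor vanishes;
\item $\beta$ is an alternating bicharacter of $X(\bT)$ with trivial radical.
\end{itemize}
\end{definition}

By Proposition \ref{prop:quant}, restriction to $\bT$ is a Hopf algebra map $p:\Qu(\kk[\bS])\to\kk X(\bT)$. Choose a bicharacter $\sigma$ of $X(\bT)$ with $\sigma(a,b)/\sigma(b,a)=\beta(a,b)$; it is unique up to a coboundary. We define $\Qu(\Pd)$ as the deformation of $\Qu(\kk[\bS])$ by the 2-cocycle $\sigma(p\ot p)$. Explicitly, if $x,y$ have bidegrees $(a,b)$, $(a',b')$ for the coactions given by $p$, their product is multiplied by $\sigma(a,a')/\sigma(b,b')$. Consequently,
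\begin{equation}\label{eq:twist}
\text{the conjugate of $x$ by $\gamma\in X(\bS)$ is multiplied by }\beta(p(\gamma),ab^{-1}).
\end{equation}

\begin{theorem}\label{th:one}
The assignment $\Pd\mapsto\Qu(\Pd)$ is a bijection from isomorphism classes of Poisson data to isomorphism classes of link-indecomposable pointed Hopf algebras with finite $\GK$, torsion-free group of group-likes, and no label other than 1. The diagram of $\Qu(\Pd)$ is an affine domain, with the Hilbert series of a graded polynomial algebra in $\dim\bS_u$ variables.
\end{theorem}

\begin{proof}
The last claim holds for $\Qu(\kk[\bS])$ by Lemma \ref{lem:filt} and Proposition \ref{prop:quant}. The twist rescales the products of homogeneous elements for the grading by the orderable group $X(\bS)$, so the claim holds for $\Qu(\Pd)$. By Lemma \ref{lem:GK} and \eqref{eq:twist}, $\Qu(\Pd)$ belongs to the stated class.

Let now $K$ be in this class and $\Lambda=G(K)$. Then $\Lambda$ is abelian by Lemma \ref{lem:basic} (b). Any finite subset of $V$ lies in a finite-dimensional Yetter-Drinfeld module $W$ over a finitely generated subgroup. By \eqref{eq:one}, $\B(W^{ss})$ is a quantum polynomial algebra in $\dim W$ variables. Hence $\dim V\le\GK K$, and $\Lambda$ is free abelian of finite rank.

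Let $(h_i,\eta_i)$ be the degrees and characters of the composition factors of $V$. By \eqref{eq:one}, $\eta_j(h_i)=\eta_i(h_j)^{-1}$. So $\beta(h_i,h_j)=\eta_j(h_i)$ extends to a well-defined alternating bicharacter of $\Lambda$. The only eigenvalue of $\gamma\in\Lambda$ on $R_h$ is $\beta(\gamma,h)$. Let $\bar\Lambda$ be the quotient of $\Lambda$ by the radical of $\beta$. Let $\pi$ be given by Lemma \ref{lem:retr} for the conjugations by a basis of $\Lambda$, and let $p:K\to\kk\bar\Lambda$ be the induced coalgebra map.

We claim that $p$ is multiplicative. It suffices to show that $\phi=\beta(\gamma,p(-))\in K^*$ is multiplicative for each $\gamma\in\Lambda$. By \eqref{eq:bigr}, the convolution $\phi*\id*\phi^{-1}$ is the semisimple part of the conjugation by $\gamma$; so it is an algebra automorphism. Thus $u=\phi\circ m$ and $v=\phi\ot\phi$ satisfy
$$u*m*u^{-1}=v*m*v^{-1}.$$
Applying $\phi$, we see that $u$ and $v$ commute in $(K\ot K)^*$. Both factor through coalgebra maps to group algebras, so they act diagonalizably on comodules. They agree on the coradical. Hence $u*v^{-1}$ is both semisimple and unipotent, and $u=v$.

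Choose $\sigma$ for $(\bar\Lambda,\beta)$ as above, and let $A$ be the deformation of $K$ by $\sigma^{-1}(p\ot p)$. By \eqref{eq:twist}, $A$ is admissible. A cocycle deformation does not change the powers of a subcoalgebra, so $\GK A<\infty$ and $\bar A$ is an affine domain. Then $\Qu^{-1}(A)$ is a commutative pointed Hopf algebra and an affine domain. That is, it equals $\kk[\bS]$ with $\bS$ connected and solvable. The surjection $p:\kk[\bS]\to\kk\bar\Lambda$ is a map of Poisson Hopf algebras, for the zero bracket on $\kk\bar\Lambda$, and it defines $\bT$. Thus $K=\Qu(\bS,\bT,\beta)$.

Finally, suppose that $K=\Qu(\bS',\bT',\beta')$, with projection $p'$. By \eqref{eq:twist}, $\beta'$ pulls back to $\beta$, so that $X(\bT')=\bar\Lambda$. Also $\phi'=\beta(\gamma,p'(-))$ induces the same automorphism as $\phi$. As before, $\phi$ and $\phi'$ commute, are semisimple and agree on the coradical. Hence $p'=p$, and the two data are isomorphic by Proposition \ref{prop:quant}.
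\end{proof}

Let $G$ be a group containing $\Lambda=X(\bS)$ as a normal subgroup. An action of $G$ on $\Qu(\Pd)$ by Hopf algebra automorphisms is \emph{compatible} if it extends the conjugation on $\Lambda$, and the elements of $\Lambda$ act on $\Qu(\Pd)$ by conjugation. Identifying the two copies of $\Lambda$ in the smash product, we get the Hopf algebra
$$\Qu(\Pd,G)=\Qu(\Pd)\ot_{\kk\Lambda}\kk G .$$
It is pointed with group $G$, and has the same diagram as $\Qu(\Pd)$.

\begin{proof}[Proof of Theorem \ref{th:B}]
(a) $\Rightarrow$ (b). An eigenvector $x\in V$ whose label has order $N>1$ satisfies $x^N=0$ in $\gr H$.

(b) $\Rightarrow$ (c). By Theorem \ref{th:A}, $H\simeq U(\D,K)$, and $K$ has no label other than 1. By Theorem \ref{th:one}, $K^\circ\simeq\Qu(\Pd)$. Since $K=\oplus_tK^\circ t$, we have $K\simeq\Qu(\Pd,G)$.

(c) $\Rightarrow$ (a). Let $K=\Qu(\Pd,G)$. By Theorem \ref{th:one}, Lemma \ref{lem:GK} and $(*)$, $\gr K$ is a domain and $\GK K=\GK\kk G+\dim\bS_u$. So Theorem \ref{th:A} applies to $H$ and gives $\GK H$. Theorem \ref{th:split}, applied to $\gr H$, shows that $\gr H\simeq U(\D',\gr K)$ for some $\D'$. This is a domain by Theorem \ref{th:U}.
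\end{proof}

\section{Noetherianity}\label{sec:noeth}

We use three facts on a finite-dimensional braided vector space $W$ of diagonal type.
\begin{itemize}
\item If $\GK\B(W)<\infty$, then the root system of $W$ is finite \cite{AG}.
\item In the Dynkin diagrams with finite root system, the number of neighbours of a vertex is bounded by an absolute constant. Indeed, in the tables of \cite{H2} it is at most 3 outside of bounded rank.
\item If the root system is finite, then $\B(W)$ has finitely many PBW generators and is Noetherian, see \cite{An} and \cite[\S5.1]{AHV}. In particular it is finitely presented.
\end{itemize}
The proof below degenerates a braided Hopf algebra to a Nichols algebra. Compare with the Noetherianity criterion in terms of the core in \cite{AHV}.

\begin{prop}\label{prop:noeth}
Let $A$ be an affine connected graded Hopf algebra in Yetter-Drinfeld modules over an abelian group $\Gamma$, with $\GK A<\infty$. Then $A$ is Noetherian, and $\dim A^{\le n}\asymp n^d$ for an integer $d$.
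\end{prop}

\begin{proof}
Degrees refer to the given grading. All filtrations below are compatible with it and finite in each degree. So they preserve the Hilbert series, and Noetherianity lifts from the associated graded algebra.

By \S\ref{ss:filt}, two such filtrations lead from $A$ to a pre-Nichols algebra $A_0$ of the finite-dimensional module $W_0=Q(A)^{ss}$. Let $A_{2n+1}$ be the associated graded of $A_{2n}$ for the coradical filtration. Let $A_{2n+2}$ be the associated graded of $A_{2n+1}$ for the powers of the augmentation ideal. Thus $A_{2n}$ is a pre-Nichols algebra of $W_n=Q(A_{2n})$. All these algebras are graded by \emph{types} $\tau=(e,g,\chi)\in\N_0\times\Gamma\times\widehat\Gamma$, where $e$ is the degree. The pairs $(g,\chi)$ that occur are products of those that occur in $W_0$.

Let $t_i(n,\tau)$ be the dimension of $\Tor_i^{A_n}(\kk,\kk)$ in type $\tau$. The spectral sequence of the filtered bar complex gives
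\begin{equation}\label{eq:tor}
t_2(n,\tau)\le t_2(n+1,\tau),\qquad0\le t_1(n+1,\tau)-t_1(n,\tau)\le t_2(n+1,\tau).
\end{equation}
Since $t_1(n,\tau)\le\dim A^e$, the $W_n$ stabilize in each degree. Call the limit $W\supset W_0$. The space of primitive elements of $A_{2n}$ contains $W_n$ and embeds in $Q(A_{2n+1})$. So, given $e$, for large $n$ it equals $W_n$ in degrees $\le e$. Then $A_{2n}$ agrees with $\B(W)$ in these degrees. Hence $\B(W)$ has the Hilbert series of $A$. Moreover, by \eqref{eq:tor}, a type that occurs in $W$ but not in $W_0$ is the type of a minimal relation of $\B(W)$.

We claim that $\dim W<\infty$. Every finite subdiagram of $W$ has a Nichols algebra with finite $\GK$. So only finitely many vertices are in $W_0$ or adjacent to it. Any other vertex $(g,\chi)$ satisfies $\chi(h)\eta(g)=1$ for all $(h,\eta)$ in $W_0$, hence for all $(h,\eta)$ in $W$, including itself. It is therefore isolated, with label $\pm1$. At most $\GK A$ of these vertices have label 1. Thus $W=W'\oplus W''$, where $W'\supset W_0$ is finite-dimensional and $W''$ is spanned by isolated vertices with label $-1$.

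The algebra $\B(W)$ is presented by finitely many relations of $\B(W')$, the braided commutators between $W'$ and $W''$, and relations in $W''\ot W''$. The types of these last relations have label 1, so they do not occur in $W''$. Hence each vertex of $W''$ of large degree $e$ has the type of a commutator between $W'$ and $W''$. So $W''$ has a vertex with degree in $[e-s,e-1]$, where $s$ is the top degree of $W'$. If $\dim W''=\infty$, it follows that the $n$-th smallest degree of a vertex is $O(n)$. Then $\B(W'')$ has $2^n$ independent elements of degree $O(n^2)$, contradicting $\GK A<\infty$. The claim is proved.

So the $W_n$ stabilize, and $A_{2n}=\B(W)$ for large $n$. This algebra is Noetherian, and its PBW basis shows that $\dim A^{\le n}\asymp n^d$, where $d$ is the number of generators of infinite height.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:D}]
A pointed Hopf algebra is the directed union of its affine Hopf subalgebras, so we may assume that $H$ is affine. Let $C$ be a finite-dimensional subcoalgebra that generates $H$. Then $G\cap C$ generates $G$. By the theorems of Gromov and Bass, $G$ is nilpotent-by-finite and $\GK\kk G$ is an integer.

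Let $(C_j)$ be the coradical filtration of $C$, and $D_j=\kk G\,C_j\,\kk G$. The spaces
$$F_n=\sum_{j_1+\dots+j_r\le n}D_{j_1}\cdots D_{j_r}$$
form a Hopf filtration with $F_0=\kk G$, and $\gr_FH=A\#\kk G$ is affine. So $Q(A)$ is a finitely generated $G$-module. By \eqref{eq:Q} and Lemma \ref{lem:basic}, $Q(A)$ is finite-dimensional and its support generates an abelian group $\Gamma$. Hence Proposition \ref{prop:noeth} applies to $A$. As $G$ is polycyclic-by-finite, $A\#\kk G$ is Noetherian \cite[Prop. 1.6]{P}, and so is $H$. Finally $\GK H$ is an integer by Lemma \ref{lem:GK}.
\end{proof}

\appendix

\section{Generic data over a Hopf algebra and $U(\D,K)$}

Let $K$ be a pointed Hopf algebra and $G=G(K)$. When $K$ is the group algebra of a free abelian group of finite rank, the notions below are those of \cite{AS}, up to rescaling the generators.

\begin{definition}
A \emph{generic datum} over $K$ is a pair $\D=(M,\lambda)$, where $M$ is a Yetter-Drinfeld module over $K$ with a basis $e_1,\dots,e_\theta$, $\theta\ge0$, and $\lambda:M\ot M\to\kk$ is a $K$-invariant form, such that:
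\begin{itemize}
\item the coaction is $e_i\mapsto g_i\ot e_i$ with $g_i\in G$, and $g_i\cdot e_j=q_{ij}e_j$;
\item no $q_{ii}$ is a root of 1, and $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type;
\item the lines $\kk e_i$ are stable under $K^\circ$ and are permuted by $G$;
\item the scalars $\lambda_{ij}=\lambda(e_i\ot e_j)$ satisfy $\lambda_{ji}=-q_{ji}\lambda_{ij}$, and vanish if $i\sim j$.
\end{itemize}
Here $i\sim j$ means that $i$ and $j$ lie in the same component of the Dynkin diagram. We write $\Delta^+_\D$ for the set of positive roots of $(a_{ij})$.
\end{definition}

\begin{definition}
$U(\D,K)$ is the quotient of the bosonization $T(M)\#K$ by the relations
\begin{equation}\label{eq:rels}
\begin{aligned}
(\ad e_i)^{1-a_{ij}}e_j&=0,&&i\sim j,\ i\ne j,\\
e_ie_j-q_{ij}e_je_i&=\lambda_{ij}(1-g_ig_j),&&i\not\sim j .
\end{aligned}
\end{equation}
\end{definition}

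The relations are skew-primitive, so $U(\D,K)$ is a pointed Hopf algebra. The Nichols algebra $B=\B(M)$ is a twist of a tensor product of algebras $U_q^+(\mathfrak g)$. It is presented by \eqref{eq:rels} with $\lambda=0$. It is an iterated Ore extension in $|\Delta^+_\D|$ root vectors, which are $\N_0^\theta$-homogeneous. In particular it is Noetherian of finite global dimension, and $\dim B^{\le n}\asymp n^{|\Delta^+_\D|}$. See \cite{AS,HS}. Let $\widetilde B\subset T(M)$ be a graded subspace that projects isomorphically onto $B$.

\begin{theorem}\label{th:U}
Let $U=U(\D,K)$.
\begin{enumerate}
\item[(a)] The multiplication $\widetilde B\ot K\to U$ is bijective. The associated graded of $U$ for the degree in $M$ is $B\#K$, and $P_g(U)=P_g(K)\oplus M_g$.
\item[(b)] $\GK U=\GK K+|\Delta^+_\D|$.
\item[(c)] If $K$ is a domain with finite $\GK$, then so is $U$.
\end{enumerate}
\end{theorem}

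\begin{proof}
Let $G'$ be the stabilizer of all the lines $\kk e_i$. It is a normal subgroup of finite index. Let $K'=K^\circ G'$. Then $K=\oplus_{t\in G/G'}K't$, and there is a Hopf algebra map $K\to\kk[G/G']$. The Hopf algebra $K'$ acts on $e_i$ by a character $\chi_i$. The $\chi_i$ commute, as the braiding is $K'$-linear.

(a). Let $\lambda_{ij}\ne0$. Then $\chi_i\chi_j=\varepsilon$, and the Yetter-Drinfeld condition for $e_i\ot e_j$ says that $g_ig_j$ is central in $K'$. Also $i$ determines $j$: if $\chi_j=\chi_l$ and $\lambda_{il}\neq0$, then $q_{jj}=q_{ii}^{-1}=q_{ll}$ and $q_{jl}q_{lj}=q_{jj}^2$, so $l=j$. Hence, after rescaling, $\lambda_{ij}\in\{0,1\}$ for $i<j$.

Let $\Z^\theta$ have basis $y_1,\dots,y_\theta$, and let it act on $M$ through $\psi:y_i\mapsto g_i$. Let $Z$ be the subgroup generated by the $y_iy_j$ with $\lambda_{ij}\ne0$. Let $A$ be the quotient of $T(M)\#\kk Z$ by \eqref{eq:rels}, with $y_iy_j$ in place of $g_ig_j$. It is spanned by $\widetilde B\ot\kk Z$, and it maps to the Hopf algebra of \cite{AS} over $\Z^\theta$. The latter is isomorphic to $\widetilde B\ot\kk\Z^\theta$ as a vector space by \cite[Th. 4.3]{AS}. Hence $A\simeq\widetilde B\ot\kk Z$.

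Let $K$ act on $\kk Z$ through $\kk[G/G']$, by permuting the indices. Since $\lambda$ is invariant, $A$ is a $K$-module algebra. In $A\#K$ the elements $\hat z=z^{-1}\#\psi(z)$, $z\in Z$, commute with $A$ and with $K'$, and they are permuted by conjugation by $G$. So the ideal generated by the $\hat z-1$ is $\sum_zA(\hat z-1)K$. The quotient by this ideal is $U$. Therefore $U\simeq A\ot_{\kk Z}K\simeq\widetilde B\ot K$, and the associated graded is $B\#K$. If the leading term of an element of $P_g(U)$ has positive degree, then it is a primitive element of $B$, so it lies in $M_g$. This proves (a).

(b). Let $C\subset K$ be a finite-dimensional subcoalgebra containing 1 and all $g_ig_j$. In $U$ we have $CM\subset MC$ and $M^j\subset\widetilde B^j+M^{j-2}C$. Hence
$$(M+C)^n\subset\widetilde B^{\le n}C^n\subset(M+C)^{2n},$$
and (b) follows from (a).

(c). It suffices to prove that $E=B\#K$ is a domain. We use a rank argument in the style of \cite{W}. Let $D\supset D'$ be the division rings of fractions of $K\supset K'$. The sum $\oplus_tD't$ is a domain, finite-dimensional over $D'$, so it equals $D$.

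Each $E^n$ is free of finite rank over $K$ on both sides. If $0\ne s\in K$, then $E^ns$ and $sE^n$ have full rank, as left and right $K$-modules respectively. So $K-0$ is an Ore set of regular elements in $E$. The localization $\widetilde E=B\ot D=D\ot B$ is graded, with degree zero part $D$. The root vectors normalize $K'$, acting by winding automorphisms. Hence $\widetilde E'=B\ot D'$ is an iterated Ore extension of $D'$, and thus a Noetherian domain. Since $\widetilde E=\oplus_t\widetilde E't$, the ring $\widetilde E$ is left Noetherian.

The right module $D=\kk\ot_B\widetilde E$ has finite projective dimension, because $\widetilde E$ is free over $B$. So the minimal graded free resolution of a finitely generated graded left $\widetilde E$-module $N$ is finite. Consequently the Hilbert series of $N$ over $D$ is $p_N(z)h(z)$, where $h$ is the Hilbert series of $B$ and $p_N\in\Z[z^{\pm1}]$. The integer $\rho(N)=p_N(1)$ is additive and invariant under shifts, and $\rho(\widetilde E)=1$.

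Let $N$ be a graded left ideal and $0\ne u\in N$ of degree $d$. Then $N$ contains $\widetilde E'u\simeq\widetilde E'$. Hence $p_N(z)\ge z^d/[G:G']$ for $0<z<1$, and so $\rho(N)\ge1$. Now let $u\ne0$ be any homogeneous element, with left annihilator $I$. Since $1=\rho(\widetilde Eu)+\rho(I)$, we conclude that $I=0$. Thus $\widetilde E$ is a domain.
\end{proof}

\end{document}
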